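\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PC}{\mathbb{P}^2_{\mathbb{C}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RA}{\mathcal{R}_A}
\newcommand{\cqd}{\ \hfill\rule[-1mm]{2mm}{3.2mm}\medskip}
\newcommand{\pf}{\noindent{\it Proof}: }
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Vector Fields, Invariant Curves and Reduction Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that finds all the invariant algebraic curves of a plane polynomial vector field with algebraic coefficients, provided that, after reduction of singularities, at least one singular point has no holomorphic first integral. Nothing is assumed about the curves or about the other singular points, which may be dicritical. For these vector fields this solves the Poincar\'e problem for invariant curves, in the form posed by Prelle and Singer. As a consequence, the existence of algebraic limit cycles is decidable for all real quadratic vector fields with algebraic coefficients.
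\end{abstract}

\maketitle

\section{Introduction}

Since Darboux, the first step in integrating a polynomial vector field on the plane has been to look for its invariant algebraic curves. For curves of a given degree $n$ this is a finite computation. Pereira showed in \cite{P1} that they are factors of an explicit determinant, the extactic curve $\mathcal{E}_n$, which vanishes identically only if there is a rational first integral. The difficulty is to know when to stop. To bound the degree of the irreducible invariant curves of a given vector field is the Poincar\'e problem for invariant curves. It is the step that Prelle and Singer left open in their procedure for finding elementary first integrals, see \cite{PS}.

For a foliation of degree $d$, Cerveau and Lins Neto obtained the bound $d+2$ when the curve is nodal, and Carnicer obtained it when the curve contains no dicritical singularity, see \cite{CL} and \cite{Ca}. In general no bound depends on $d$ alone, even for quadratic vector fields without rational first integral, see \cite{MO} and \cite{ChL}. The known bounds that allow dicritical singularities need further information, such as the local branches of the curve \cite{CC,GeM}, its genus \cite{P3}, or generic behavior at infinity \cite{Wa}. For Liouvillian integrable foliations without rational first integral, the degree of an integrating factor is bounded in \cite{CLP}. The general methods for finding invariant curves still take a degree bound as part of their input, see \cite{Ch} and the recent account in \cite{DFMM}.

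The goal of this paper is to compute such a bound. We say that a foliation has a {\it non--integrable singularity} if, after Seidenberg's reduction, some singular point has no non--constant holomorphic first integral.

\begin{theorem}\label{main}
There is an algorithm which, given a foliation on $\PC$ defined over $\overline{\Q}$ and having a non--integrable singularity, computes a bound for the degrees of its irreducible invariant algebraic curves, and lists these curves.
\end{theorem}

A single point suffices: one singularity whose quotient of eigenvalues is not rational, one saddle--node, or one weak focus. The foliations left out are those whose reduced model has a holomorphic first integral near every point. For them we obtain only a partial result, see Theorem \ref{precise}.

In the first part we show that, on the reduced model, the classes of the invariant curves lie in finitely many computable progressions $C_0+kL$, where $L^2=0$. This gives a bound unless $L$ is a non--zero nef class for which no effective multiple can be found.

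In the second part we bound $k$ in this remaining case. We reduce an invariant curve $C$ of very large degree $n$ modulo a prime $p$ which is a {\it small fraction of $n$}. If the reduction of the foliation is not $p$--closed, its invariant curves lie in the $p$--divisor, whose degree is linear in $p$. This alone bounds nothing, because the reduction of $C$ may have multiple components. Our main technical result, Theorem \ref{key}, comes from showing that large multiplicities of these components reappear in the $p$--divisor. To prove it we follow the $p$--adic sheets of $C$ that collapse onto a component, and build from them a first integral to high order along that component.

Several ingredients come from earlier work. Chern classes of invariant curves are the tool of Jouanolou's proof of Darboux's theorem \cite{J}. The values of a cofactor at the singular points are used in \cite{Wa} and \cite{CGG}, and the Picard lattice of the reduced model is used in \cite{GM}. The $p$--divisor is studied in \cite{P2} and \cite{Me}; Mendson uses it to exclude invariant curves of foliations for which a degree bound is already known. The idea of bounding an integer in an integration problem by reduction modulo primes goes back to Risch \cite{Ri}.

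\part{Classes of Invariant Curves}

\section{Reduced Foliations and Cofactors}\label{setup}

We refer to \cite{Br} for the basic facts on foliations. Let $\F$ be a foliation on $\PC$ defined over $\overline{\Q}$. After finitely many blow--ups we get a surface $S$ on which the foliation, still denoted by $\F$, has reduced singularities. Locally $\F$ is generated by a vector field $X$ with isolated zeros, whose coefficients generate the ideal $I_Z$ of the singular scheme $Z$. Contraction with $X$ gives an exact sequence
\begin{equation}\label{seq}
0 \to N^* \to \Omega^1_S \to I_Z\otimes K_{\F} \to 0 ,
\end{equation}
where $N$ is the normal bundle of $\F$. In additive notation $K_S=K_\F-N$.

At a point $z\in Z$ the linear part of $X$ is, up to a constant,
\[
X_0=x\partial_x+\lambda y\partial_y, \qquad \lambda\notin\Q_{>0}.
\]
There are exactly two invariant formal branches at $z$, the {\it separatrices}. They are smooth and transverse. If $h$ is one of them, $h'$ will denote the other. An equation $f$ of $h$ satisfies $X(f)=\kappa_hf$, and the class of $\kappa_h$ in $\OO_{Z,z}$ does not depend on $f$. If $\lambda\ne0$, then $\kappa_h$ and $\kappa_{h'}$ are the eigenvalues, and $\lambda_h=\kappa_h/\kappa_{h'}$ is the Camacho--Sad index of $h$. If $\lambda=0$, the formal normal form $x(1+\nu y^{\ell-1})\partial_x+y^\ell\partial_y$, $\ell\geq2$, shows that $\kappa_h$ and $\kappa_{h'}$ are linearly independent in $\OO_{Z,z}$.

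Let $C$ be a reduced invariant curve with local equation $s$. Put $\iota_h=1$ if $h$ is a branch of $C$, and $\iota_h=0$ otherwise. Then the {\it cofactor} $X(s)/s$ satisfies
\begin{equation}\label{cof}
X(s)/s=\iota_h\kappa_h+\iota_{h'}\kappa_{h'} \quad \text{in } \OO_{Z,z}.
\end{equation}

We fix a Galois number field $\K$ over which $\F$, the blow--ups, the points of $Z$ and their separatrices are defined. We also fix a very ample $H$ with $H-K_S$ ample, and write $\deg D=H\cdot D$. It is enough to bound this degree for the invariant curves on $S$.

A quantity is {\it computable} if an algorithm produces it from the coefficients of $\F$. We use freely the standard effective operations on varieties over number fields, such as computing coherent cohomology and testing whether a class is effective or very ample.

\section{The Class of an Invariant Curve}

\begin{proposition}\label{classes}
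One can compute a class $L\in\Pic(S)$ and a finite set $\mathcal T\subset \Pic(S)$ with the following properties.
\begin{enumerate}
\item Either $L=0$ or $\deg L>0$. The Chern class of $L$ lies in the image of $H^1(S,N^*)\to H^1(S,\Omega^1_S)$.
\item $L^2=L\cdot N=0$, and $L\cdot C_0=0$ for every $C_0\in\mathcal T$.
\item Every reduced invariant curve has class $C_0+kL$ with $C_0\in\mathcal T$, $k\in\Z$.
\end{enumerate}
\end{proposition}

\pf Consider the composition
\[
\Phi:\Pic(S)\longrightarrow H^1(S,\Omega^1_S)\longrightarrow H^1(S,I_Z\otimes K_\F).
\]
It is a computable homomorphism from a lattice to a finite dimensional $\K$--vector space, so its kernel and its fibers are found by linear algebra over $\Q$. By (\ref{seq}), the Chern classes of the elements of $\ker \Phi$ come from $H^1(S,N^*)$. Since $N^*\wedge N^*=0$, the intersection form vanishes on $\ker\Phi$. By the Hodge index theorem $\ker\Phi=\Z L$ for a class $L$ as in (1).

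If the local $1$--forms $\omega_i$ define $\F$, write $d\omega_i=k_i\wedge\omega_i$ with $k_i$ a section of $K_\F$. The image of $c_1(N)$ in $H^1(S,K_\F)$ is the coboundary of $(k_i)$, hence zero. The pairing $N^*\otimes\Omega^1_S\to K_S$ factors through $N^*\otimes K_\F$, and so $L\cdot N=0$.

Let $C$ be a reduced invariant curve with local equations $s_i$. Its Chern class is given by the cocycle $d\log(s_i/s_j)$. Hence $\Phi(C)$ is, up to sign, the image under the connecting map $H^0(Z,K_{\F}|_Z)\to H^1(S,I_Z\otimes K_\F)$ of the section defined by the cofactors. By (\ref{cof}) this section belongs to a computable finite set. This gives (3). Finally, $N^*$ maps to zero in the cotangent bundle of the normalization of $C$, so $L\cdot C=0$. We may therefore discard from $\mathcal T$ the classes not orthogonal to $L$. \cqd

In particular $C^2=C_0^2$ is bounded. If $L=0$, the degree of $C$ is bounded too. In two other cases we can conclude at once.

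\begin{proposition}\label{easy}
Suppose $L\neq0$, and that we are given either an irreducible curve $B$ with $L\cdot B<0$, or an effective divisor $D\in|mL|$, $m\geq1$. Then one can compute a bound for the degrees of the irreducible invariant curves.
\end{proposition}

\pf Let $C$ be such a curve, of class $C_0+kL$. In the first case either $C=B$ or $(C_0+kL)\cdot B\geq0$, which bounds $k$ from above.

In the second case we may assume that $C$ is not a component of $D$. As $C\cdot D=0$, the two are disjoint. So $C_0+kL$ is trivial on the scheme $jD$ for every $j\geq1$.

For a given $j$, the set of $k$ with this property is computable. Indeed, $\Pic(jD)$ has an explicit filtration whose quotients are a lattice, the product of the Jacobians of the normalized components, a torus and a vector group, see \cite[\S9.2]{BLR}. In each of these groups we can solve an equation $Q+kP=0$. In the lattice and in the vector group this is linear algebra. In the other two, either $P$ is torsion or it has positive canonical height, and then heights bound $k$; see \cite{Ma} for much more. The solution set is empty, a point, or an arithmetic progression. In the last case we substitute the progression and pass to the next quotient. In the same way we compute the order of $L$ in $\Pic(jD)$.

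If $L|_D$ has infinite order, there is at most one $k$ for each $C_0$ and we are done. Otherwise let $e$ be its order. If $L|_{eD}$ has infinite order we are done again. If not, $eL|_{eD}$ is a torsion element of the unipotent group $\ker(\Pic(eD)\to\Pic(D))$, so it is trivial. Then $\OO_{eD}(eD)$ is trivial, and $H^1(S,\OO_S)=0$ gives $h^0(S,eD)\geq2$. Some member of $|eD|$ meets $C$, and it contains $C$ because $C\cdot D=0$. Thus $\deg C\le e\deg D$. \cqd

\part{Invariant Curves Modulo $p$}

\section{Reduction of Foliations and Curves}

Let $\mathfrak p$ be a prime of $\K$ with residue characteristic $p$. {\it Large} will always mean larger than a computable number. For $p$ large, $\mathfrak p$ is unramified, so its local ring embeds in the ring $W$ of Witt vectors of $\FF=\overline{\FF}_p$. Any explicit finite list of data and identities over $\K$ extends over $W$ for $p$ large. In particular this applies to the blow--ups defining $S$, to the foliation, to the ampleness of finitely many given classes, and to a cocycle representing $c_1(L)$ with values in $N^*$. We may also assume that $Z$ is finite and flat over $W$, that its points remain distinct, and that the non--zero eigenvalues and the differences of the two eigenvalues are units. At saddle--nodes we may assume that $\kappa_h$ and $\kappa_{h'}$ remain independent.

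A bar denotes reduction to $\FF$. We identify $\Pic(\overline S)$ with $\Pic(S)$. If $C$ is a reduced invariant curve defined over $\K$, its closure over $W$ has local equations $s$, not divisible by $p$, with $X(s)\in(s)$. We write
\[
\overline C=\sum\mu_AA,
\]
where the $A$ are distinct irreducible curves on $\overline S$.

\subsection{The $p$--divisor}
On $\overline S$ the operator $X^p$ is again a derivation. The foliation $\overline\F$ is {\it $p$--closed} if $X\wedge X^p=0$. Otherwise the local expressions $X\wedge X^p$ define an effective divisor $\Delta_p$ of class $pK_\F+N$, the {\it $p$--divisor}, see \cite{P2} and \cite{Me}. It contains every reduced invariant curve, since both $X$ and $X^p$ are tangent to such a curve.

The next statement is an effective form of a known local fact, compare \cite{McQ} and \cite{Liu}.

\begin{proposition}\label{primes}
If $\F$ has a non--integrable singularity, then a finite search detects it and produces a number $T_0$ with the following property. For every $T\geq T_0$ there is a prime $\mathfrak p$ with $T\le p\le2T$ for which $\overline\F$ is not $p$--closed.
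\end{proposition}

\pf If $\overline\F$ is $p$--closed then $X^p=gX$, and $g$ is regular because the zeros of $X$ are isolated. At a singular point the linear parts give $g(0)=1$ and $\lambda^p\equiv\lambda \pmod{\mathfrak p}$.

If some $\lambda$ is irrational, choose an automorphism of $\K$ which moves it. For the large primes having this automorphism as Frobenius, $\lambda^p\not\equiv\lambda$. Chebotarev's theorem with its unconditional effective error term \cite{LO} provides $T_0$.

Otherwise, at a non--integrable point write $\lambda=-\alpha/\beta$, with $\alpha\geq0$ and $\beta\geq 1$ coprime, and put $u_0=x^\alpha y^\beta$. By \cite{MM} there is no formal first integral. So the attempt to correct $u_0$ to a first integral, degree by degree, fails after finitely many steps. It yields a polynomial $u$ such that the lowest term of $X(u)$ is a non--zero multiple of a power of $u_0$. This persists modulo large $p$. As $X_0(u_0)=0$, the series $X^p(u)$ has higher order than $X(u)$, which contradicts $g(0)=1$. \cqd

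\subsection{Multiplicities of the reduction}
If an irreducible curve $A\subset\overline S$ has multiplicity $m$ at some point, then $m\le\deg A$ and $m(m-1)\le A^2+K_S\cdot A+2$. Hence
\begin{equation}\label{adj}
0\le m^2\le A^2+4\deg A .
\end{equation}

\begin{definition}
Suppose $L\neq0$ and let $\eta>0$ be rational. Let $\mathcal A_\eta$ be the set of classes $A$ with $0<\deg A<1/\eta$ and $A^2\geq-4\deg A$. It is finite by the Hodge index theorem. An {\it $\eta$--certificate} is the choice, for each $A\in\mathcal A_\eta$ which is effective on $S$, of a very ample class $H_A$ such that
\[
H_A\cdot L<\eta\,(\deg L)\,H_A\cdot A .
\]
\end{definition}

\begin{proposition}\label{mult}
If $L\ne0$ is nef and has no effective multiple, then $\eta$--certificates exist for every $\eta$. From any $\eta$--certificate one can compute $n_1$ such that, if $p\geq n_1$ and $C$ is a reduced invariant curve over $\K$ of degree $n\geq n_1$, then $\overline C$ has multiplicity at most $3\sqrt\eta\,n$ at every point.
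\end{proposition}

\pf For the first assertion it suffices to see that $L-tA$ is not pseudoeffective when $A\ne0$ is effective and $t>0$ is rational. Otherwise take its Zariski decomposition $P+E$. As $L$ is nef and $L^2=0$, we get $L\cdot P=0$. So $P=t'L$ by the Hodge index theorem. Then $(1-t')L=E+tA$ in $\Pic(S)\otimes\Q$, and a positive multiple of $L$ is effective.

Now suppose that a certificate is given. For $p$ large the $H_A$ are ample on $\overline S$, and the non--effective classes of $\mathcal A_\eta$ remain non--effective. If $\mu_A>\eta n$ for some component $A$, then its class lies in $\mathcal A_\eta$ and $H_A\cdot C/n>\eta H_A\cdot A$. This is impossible for $n$ large, because $C/n=L/\deg L+O(1/n)$. So $\mu_A\le\eta n$ for all $A$. Using (\ref{adj}), and $\mult_zA\cdot\mult_zB\le A\cdot B$ for $A\neq B$, we obtain for $n$ large
\[
(\mult_z\overline C)^2\le C^2+4\sum\mu_A^2\deg A\le C_0^2+4\eta n^2\le9\eta n^2 .
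\]
\cqd

The next two sections are devoted to the following result.

\begin{theorem}\label{key}
Suppose $L\neq0$. One can compute an integer $c$ with the following property. Let $C$ be a reduced invariant curve defined over $\K$, and let $p\geq c$. If $\overline\F$ is not $p$--closed and $\overline C$ has multiplicity at most $p/c$ at every point, then $\deg C\le cp$.
\end{theorem}

In these two sections we keep the hypotheses of the theorem, and we assume, as we may, that $n=\deg C$ is large. The constants implied by $O(\cdot)$ are computable and independent of $C$, $\mathfrak p$ and $c$. The integer $c$ is taken large with respect to all of them.

\section{The Special Fiber}

\begin{lemma}\label{orth}
Every component $A$ of $\overline C$ is invariant and satisfies $L\cdot A=0$.
\end{lemma}

\pf Invariance follows from $X(\overline s)\in(\overline s)$ and $0<\mu_A<p$. Since $c_1(L)$ comes from $H^1(\overline S,N^*)$, its pull--back to the normalization $\widetilde A$ vanishes in $H^1(\widetilde A,\Omega^1_{\widetilde A})=\FF$. Thus $p$ divides $L\cdot A$. On the other hand, by (\ref{adj}),
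\[
k\,L\cdot A=C\cdot A-C_0\cdot A\geq\mu_AA^2-O(\deg A)\geq-O(n).
\]
As $k=n/\deg L+O(1)$, we get $L\cdot A\geq-O(1)>-p$. Hence $L\cdot A\geq0$ for every component, and $L\cdot C=0$ forces equality. \cqd

The intersection form is negative semidefinite on $L^\perp$, so the Cauchy--Schwarz inequality holds there for $\|D\|=\sqrt{-D^2}$. Recall that $N$ and $C_0$ lie in $L^\perp$.

\begin{lemma}\label{bounded}
Let $\Gamma$ be a reduced curve contained in $\overline C$, and $\delta$ the sum of the $\delta$--invariants of its singular points. Then $\|\Gamma\|=O(1)$ and $\delta=O(1)$.
\end{lemma}

\pf On the normalization $\widetilde\Gamma$ the foliation induces a rational section of $T_{\widetilde\Gamma}\otimes K_\F$. By adjunction its divisor has degree $N\cdot\Gamma-\Gamma^2+2\delta$. Its order on a branch of $\Gamma$ is at most the order of $I_Z$ on that branch. Therefore the degree is at most $\sum_{z\in\overline Z}\ell_z\mult_z\Gamma=O(1+\sqrt\delta)$, where $\ell_z$ is the length of $\overline Z$ at $z$. Since $N\cdot\Gamma=O(\|\Gamma\|)$, we obtain $\|\Gamma\|^2+2\delta\le O(1+\sqrt\delta+\|\Gamma\|)$. \cqd

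\begin{lemma}\label{singular}
At a point $z\in\overline Z$, the branches of $\overline C_{\rm red}$ are smooth and tangent to distinct eigendirections. Let $\mu_h$ be the multiplicity in $\overline C$ of the branch tangent to $h$, with $\mu_h=0$ if there is none. Then
\begin{equation}\label{cong}
(\mu_h-\iota_h)\overline\kappa_h+(\mu_{h'}-\iota_{h'})\overline\kappa_{h'}=0\quad\text{in }\OO_{\overline Z,z}.
\end{equation}
\end{lemma}

\pf In characteristic zero, blow up the singular point, then all the singular points on the exceptional divisor, and so on $r$ times. At each stage the exceptional divisor is a chain of invariant curves. The singular points on it are its corners and the two points where it meets the separatrices. For $r=O(1)$ and $p$ large the same holds over $\FF$.

The strict transform of a branch of $\overline C_{\rm red}$ can meet these divisors only at singular points of the foliation. Indeed, let $y=0$ be the last exceptional curve it meets. The order of $y$ on the branch is positive and less than $p$, and $X(y)\in(y)$. So $X$ induces on the normalized branch a vector field vanishing at the origin, and the point is singular.

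By Lemma \ref{bounded}, for a suitable $r=O(1)$ with $r>\ell_z$, the strict transforms of the branches are therefore disjoint, smooth, and transverse to the exceptional divisor at smooth points of it. Only two such points are available. So each branch is smooth and agrees up to order $r$ with the reduction of the $r$--jet of a separatrix, and distinct branches follow distinct separatrices. The cofactor of the branch following $h$ is congruent to $\overline\kappa_h$ modulo $\mathfrak m_z^{\ell_z}\subset I_{\overline Z}$. Comparing the cofactor of $\overline s$ with the reduction of (\ref{cof}) gives (\ref{cong}). \cqd

We shall use Abhyankar's lemma in the following form, see \cite[XIII.5.3]{SGA}. Consider a monic polynomial of degree less than $p$ over a complete regular local ring with separably closed residue field of characteristic $p$. If its discriminant is a unit times a monomial in a system of parameters, then it splits after adjoining roots, of order prime to $p$, of the parameters involved. Put $R=W[\varpi]$, where $\varpi$ is a root of $p$ whose order is prime to $p$ and sufficiently divisible.

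\begin{lemma}\label{regular}
At a point of $\overline C$ outside $\overline Z$ there are formal coordinates in which $s$ is a unit times $\prod_{i=1}^b(y-y_i)$, where $y_i\in \varpi R[[x]]$. For $i\neq j$, the series $y_i-y_j$ is a non--zero constant times a unit. In particular $\overline C_{\rm red}$ is smooth at this point.
\end{lemma}

\pf Choose coordinates such that $X(x)$ is a unit and $X(y)$ is not. The initial form of $\overline s$ has degree $b<p$ and is killed by $\partial_x$, so it is a multiple of $y^b$. We may thus assume that $s$ is a Weierstrass polynomial of degree $b$. Its roots are distinct and satisfy $y_i'=F(x,y_i)$, where $F=X(y)/X(x)$. Its discriminant $D$ satisfies
\[
\frac{D'}{D}=\sum_{i\neq j}\frac{F(x,y_i)-F(x,y_j)}{y_i-y_j}\in W[[x]].
\]
So $D$ has no zeros in the open unit disc, and it is a power of $p$ times a unit. By Abhyankar's lemma $y_i\in R[[x]]$. Each $y_i-y_j$ is a non--unit dividing $D$, hence a positive power of $\varpi$ times a unit. The $y_i$ have the same reduction, which a change of the coordinate $y$ makes zero. \cqd

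Thus $\overline C_{\rm red}$ is a nodal curve with nodes in $\overline Z$. We denote its branches at points of $\overline Z$ by the same letters as the separatrices they follow. For a component $A$, let $N_A$ be the normal bundle of the immersion $\widetilde A\to\overline S$.

\begin{proposition}\label{heavy}
Let $\Gamma$ be a connected component of $\overline C_{\rm red}$. Either $\mu_A=O(1)$ for every $A\subset\Gamma$, or the following holds. All the $\mu_A$, $A\subset\Gamma$, are at least $2$. Every point of $\Gamma\cap\overline Z$ is a node of $\Gamma$ and is not a saddle--node. There are positive rational numbers $\sigma_h$, with numerators and denominators $O(1)$, such that
\[
\sigma_h\sigma_{h'}=1,\qquad\lambda_h\equiv-\sigma_h \pmod{\mathfrak p},\qquad \deg N_A=-\sum_{h\subset A}\sigma_h .
\]
\end{proposition}

In the second case we say that $\Gamma$ is {\it heavy}.

\medskip
\pf By the previous lemmas, the size and the entries of the intersection matrix of $\Gamma$ are $O(1)$. For $A\subset \Gamma$ we have $\sum_{B\subset\Gamma}\mu_B\,A\cdot B=A\cdot C_0=O(1)$. If the matrix is definite, then $\mu_A=O(1)$. Otherwise, as $\Gamma$ is connected, its kernel is spanned by a vector of positive integers $m_A=O(1)$, and $\mu_A=Mm_A+O(1)$ for some real $M=O(p/c)$. We may assume that $M$ is large.

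By (\ref{cong}) there is no saddle--node on $\Gamma$. For each branch $h$ of $\Gamma$ at a point of $\overline Z$ put
\[
\sigma_h=\frac{\mu_{h'}-\iota_{h'}}{\mu_h-\iota_h}.
\]
Again by (\ref{cong}), $\sigma_h\equiv-\lambda_h\not\equiv0$. Write $m_h=m_A$ if $h\subset A$, and $m_{h'}=0$ if $\mu_{h'}=0$. Then
\[
\sigma_h=\frac{m_{h'}}{m_h}+O(1/M),\qquad \deg N_A+\sum_{h\subset A}\frac{m_{h'}}{m_h}=0 .
\]
So the integer $\mu_A(\mu_A-1)(\deg N_A+\sum_{h\subset A}\sigma_h)$ is $O(M)$.

The cofactors define a logarithmic connection on $N_A^*$ with residues $\lambda_h$. The residue theorem gives the Camacho--Sad formula $\deg N_A\equiv\sum_{h\subset A}\lambda_h$. Hence our integer is divisible by $p$, and so it is zero. This proves the formula for $\deg N_A$. It also shows that $\sum_{h\subset A}(\sigma_h-m_{h'}/m_h)=0$.

Multiply the last equality by $m_A^2$ and sum over $A$. At a node $\sigma_h\sigma_{h'}=1$. If $\mu_{h'}=0$ then $\iota_{h'}=1$, because $\sigma_h\neq0$. We obtain
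\[
\sum_{\text{nodes }\{h,h'\}}\frac{(m_h\sigma_h-m_{h'})^2}{\sigma_h}=\sum_{h:\ \mu_{h'}=0}\frac{m_h^2}{\mu_h-\iota_h}.
\]
The left side is $O(1/M^2)$, while each term on the right is at least a constant times $1/M$. So the sum on the right is empty, and then $\sigma_h=m_{h'}/m_h$ for all $h$. \cqd

\section{The Sheets of an Invariant Curve}

Throughout this section $A$ is a component of a heavy $\Gamma$, and $b=\mu_A$. Our aim is to prove that $\Delta_p\geq bA$.

\subsection{Sheets and their differences}
Let $\RA$ be the completed strict henselization, at the generic point of $A$, of the local ring of the model of $S$ over $R$. It is regular of dimension two, and its residue field is a separable closure $\FF(A)^s$ of the function field of $A$. By Weierstrass preparation and Abhyankar's lemma, $s=f_1\cdots f_b$ in $\RA$, where each $\RA/(f_i)$ is a discrete valuation ring with uniformizer $\varpi$. We call the $(f_i)$ the {\it sheets} of $C$ along $A$.

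For $i\neq j$, the image of $f_j$ in $\RA/(f_i)$ is $d_{ij}u$, where $d_{ij}$ is a power of $\varpi$ and $u$ is a unit. The rule $\theta_{ij}(\overline f_j)=\overline u$ defines a non--zero element
\[
\theta_{ij}\in N_A\otimes\FF(A)^s ,
\]
independent of the choice of the equations. For a place $v$ of $\FF(A)^s$ over $\FF$, we normalize $\ord_v$ so that it extends the order at the corresponding point of $\widetilde A$.

These orders can be computed in formal coordinates $x,y$ in which the branch of $A$ is $y=0$. Let $\Lambda$ be the completed maximal unramified extension of the $\varpi$--adic completion of $R((x))$. The place $v$ comes from an embedding of $\FF(A)^s$ into the residue field of $\Lambda$, which determines a local homomorphism $\RA\to\Lambda[[y]]$. The sheets become $(y-y_i)$ with $y_i\in\varpi\Lambda$, and $\theta_{ij}$ is the reduction of $d_{ij}^{-1}(y_i-y_j)\,\partial_y$. By Lemma \ref{regular}, $\ord_v\theta_{ij}=0$ unless $v$ lies over a node.

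\subsection{The sheets near a node}\label{node}
Let $h\subset A$ be a branch at a node, and write $\sigma=\sigma_h=\alpha/\beta$ in lowest terms. We can choose formal coordinates over $W$, centered at the singular point, such that $h$ is $y=0$ and
\[
X=x\partial_x+\lambda y\partial_y+(\text{order}\geq2),\qquad \lambda\equiv-\sigma,\qquad s=x^ay^b+p\,s_1 .
\]
Here $\mu=a+b\le p/c$.

From now on $|\cdot|$ is the absolute value of $\C_p$. A {\it function} on an annulus will mean a convergent Laurent series $f=\sum a_\nu x^\nu$ in some $x^{1/e}$, with $e$ prime to $p$. Put $|f|_t=\max|a_\nu|t^\nu$. Then $\log|f|_t$ is convex in $\log t$, and its slope is the exponent of the dominant term. The slope is constant if $f$ has no zeros. If the coefficients lie in $R$ and $\overline f\ne0$, the slope for $t$ close to $1$ is the order of $\overline f$.

Put $q=p^{1/\mu}$, $y=xw$, and let $J$ be the annulus $|q|<|x|<1$. We have
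\[
x^{-\mu}s=w^b+(q/x)^\mu s_1(x,xw),\qquad F:=\frac{xX(y)}{X(x)}\in\lambda y+x^2W[w][[x]] .
\]
So $x^{-\mu}s$ is a unit times a Weierstrass polynomial of degree $b$ in $w$ over the regular local ring $W[q][[x,q/x]]$. As in Lemma \ref{regular}, its discriminant has no zeros on $J$, and Abhyankar's lemma applies. Hence the $y_i$ are functions on $J$ with coefficients in $R$, and their differences have no zeros. They satisfy $xy_i'=F(x,y_i)$, and they are all the roots of $s$ with $|y|\le|x|$. Each $y_i$ has at most $b$ conjugates, so its exponents have a common denominator at most $b$.

We need to follow the sheets beyond $J$. Consider the sector
\[
\Sigma=\{(t_1,t_2): 0<t_1<1,\ t_1^2<t_2<t_1^{1/2}\},
\]
which is symmetric in the two variables. The {\it path} of a root $y(x)$ of $s$ is the curve $t\mapsto(t,|y|_t)$.

\begin{lemma}\label{continue}
Inside $\Sigma$, the path of a root follows a curve $t_2=\rho\,t_1^{-\sigma}$ with $\rho<1$. Each $y_i$ extends to a maximal annulus $r_i<|x|<1$ on which $|y_i|_t<t^{1/2}$, and distinct $y_i$ never meet there. If $r_i>0$ then $|y_i|_t\to r_i^{1/2}$ as $t\to r_i$, and $r_i=0$ for at most one $i$. Conversely, every root whose path lies in $\Sigma$ is the restriction of some $y_i$.
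\end{lemma}

\pf Take the Gauss norm with radii $(t_1,t_2)\in\Sigma$. The coefficient of $x^ay^b$ in $s$ is a unit, so a dominant monomial $x^iy^j$ of $s$ has $i+j\le2\mu$. The non--linear part of $X$ has operator norm less than $1$. Since $X(s)\in(s)$, the number $i+\lambda j$ is therefore congruent to the constant term of the cofactor, hence to $a+\lambda b$. The integer $\beta(i-a)-\alpha(j-b)$ is $O(p/c)$ and divisible by $p$, so it vanishes. At a zero of $s$ two monomials must be dominant. It follows that the zeros with $(|x|,|y|)\in\Sigma$ lie over finitely many curves $t_2=\rho\,t_1^{-\sigma}$.

On $U=\{|y|^2<|x|<1\}$ the function $X(x)$ does not vanish, so $C\cap U$ is \'etale over the $x$--axis. Given $t$, choose $(t,t_2)\in\Sigma$ off the curves above, with $t_2$ as close to $t^{1/2}$ as we like. Over a thin annulus around $|x|=t$, the curve $C\cap\{|y|\le t_2\}$ is a finite \'etale cover of degree at most $2\mu<p$. A Galois cover of an annulus whose degree is prime to $p$ is a Kummer cover \cite[Theorem 6.3.5]{Be}, so all these roots are functions in our sense. Hence a root can be continued, in either direction, as long as its path stays below $t_2=t_1^{1/2}$.

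If the path of $y_i$ meets $\Sigma$, then as $t$ decreases it reaches $t_2=t_1^{1/2}$, and $r_i>0$. Thus $r_i=0$ implies $|y_i|_t\le t^2$ for all $t$. Then $y_i$ is the separatrix tangent to the $x$--axis, which is smooth and unique.

Finally, as $t$ increases, a path in $\Sigma$ leaves through $t_2=t_1^2$ and cannot come back. The root then continues up to $t=1$, where it satisfies $|y|\le|x|$. \cqd

\begin{proposition}\label{noexcess}
If $v$ lies over the branch $h$ at a node, then $\ord_v\theta_{ij}=-\sigma_h$ for all $i\neq j$.
\end{proposition}

\pf Call $\varepsilon=\ord_v\theta_{ij}+\sigma$ the {\it excess} of the pair at $v$. As $y_i-y_j$ has no zeros,
\begin{equation}\label{dist}
|y_i-y_j|_t=|d_{ij}|\,t^{\varepsilon-\sigma}.
\end{equation}
On $J$, the logarithmic derivative $x(y_i-y_j)'/(y_i-y_j)$ is a difference quotient of $F$, so it differs from $\lambda$ by a function of norm less than $1$. Hence $\varepsilon\equiv0\pmod p$. The denominator of $\varepsilon$ is at most $\beta b<p$. So if $\varepsilon$ is negative, then $\varepsilon\le-1$.

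Suppose that some pair of sheets, along some component of $\Gamma$, has non--zero excess at some place. Among these finitely many pairs choose one with $|d_{ij}|$ maximal. The section $\theta_{ij}$ is rational on a finite cover of $\widetilde A$. Since $\deg N_A=-\sum\sigma_h$, its excesses, weighted by the ramification indices, add up to zero. So $\varepsilon\le-1$ at some place, and we work at the corresponding node.

Say $r_i\geq r_j$, so that $r_i>0$. For $t$ slightly larger than $r_i$ we have $|y_j|_t\le|y_i|_t=\rho\,t^{-\sigma}$. The slope in (\ref{dist}) is different from $-\sigma$, so $|y_i-y_j|_t<|y_i|_t$ on this open interval. Thus $y_i$ and $y_j$ have the same dominant term, a multiple of $x^{-\sigma}$. In suitable Kummer coordinates they are isomorphisms between annuli, and such isomorphisms preserve $|x_1/x_2-1|$ on each circle. Their inverses $x_i(y)$ and $x_j(y)$ are therefore roots of $s$, with paths in $\Sigma$, which satisfy $|x_j/x_i-1|_{t'}=|y_j/y_i-1|_t$ for $t'=\rho\,t^{-\sigma}$. By (\ref{dist}),
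\[
|x_i-x_j|_{t'}=|d_{ij}|\,\rho^{-1+(1+\varepsilon)/\sigma}\;(t')^{-(1+\varepsilon)/\sigma}.
\]
Apply Lemma \ref{continue} with $x$ and $y$ exchanged. It shows that $x_i$ and $x_j$ continue to two sheets along the branch $h'$, and the formula persists up to $t'=1$. Their excess is $-\varepsilon/\sigma\neq0$. Their constant $d$ has absolute value $|d_{ij}|\rho^{-1+(1+\varepsilon)/\sigma}>|d_{ij}|$. This contradicts maximality. \cqd

It follows that the $y_i$ are series in $\xi=x^{1/\beta}$. Otherwise some conjugate $y_j\neq y_i$ would have the same coefficient of $x^{-\sigma}$ as $y_i$, and $y_i-y_j$ could not have slope $-\sigma$.

\subsection{Triangular systems on an annulus}
The following elementary estimate is in the spirit of the bounds of Dwork and Robba \cite{DR}. What matters here is that nothing is lost as the size of the system grows up to $p$.

\begin{lemma}\label{triangular}
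Let $\partial=\xi\,d/d\xi$ and $\omega\geq18/p$. Let $G$ be a strictly lower triangular matrix of size less than $p$, with entries analytic and bounded by $1$ on the annulus $|p|^\omega<|\xi|<1$. Suppose that $\partial Y=GY$ has a fundamental matrix analytic on this annulus. Then on its middle third, $|p|^{2\omega/3}<|\xi|<|p|^{\omega/3}$, there is a unipotent triangular fundamental matrix with entries bounded by $1$. In particular the norm of every solution is constant there.
\end{lemma}

\pf The part of $G_{ij}$ with exponents prime to $p$ is $\partial f$ for some $f$ bounded by $1$. The change of basis by the elementary matrix $1+fE_{ij}$ removes this part, and otherwise affects only entries farther from the diagonal. By induction on $i-j$, we may assume that all exponents in $G$ are divisible by $p$. Shrink the annulus by the factor $|p|^{5/p}$ at each end. Now the non--constant part of $G$ is bounded by $|p|^5$.

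Every positive integer $m$ has $p$--adic valuation at most $2+m/p^2$. Hence, if $f$ has no constant term and $\partial f$ is bounded by $|p|^5$ on an annulus, then $f$ is bounded by $|p|^3$ after shrinking by $|p|^{1/p^2}$ at each end.

Take the unipotent lower triangular fundamental matrix $Y$ whose constant term is the identity. For $i>j$,
\[
\partial Y_{ij}=G_{ij}+\sum_{j<l<i}G_{il}Y_{lj}.
\]
We claim that $G_{ij}$ is bounded by $|p|^5$ and $Y_{ij}$ by $|p|^3$, after $i-j$ of the small shrinkings. By induction the sum is bounded by $|p|^8$. The left side has no constant term, so the constant term of $G_{ij}$ is bounded by $|p|^8$ too. This gives the bound for $G_{ij}$, and then the one for $Y_{ij}$. Altogether each end has moved by a factor $|p|^{\omega'}$ with $\omega'\le6/p\le\omega/3$. \cqd

\subsection{A first integral along a multiple component}

\begin{proposition}\label{divides}
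If $A$ lies in a heavy component, then $\Delta_p\geq\mu_AA$.
\end{proposition}

\pf Let $\mathcal B=\RA/(s)\subset\prod_i\RA/(f_i)$. Let $V=\mathcal B\cap R^b$ be the module of elements which are constant on each sheet. It is free of rank $b$, it is killed by $X$, and $V\cap\varpi\mathcal B=\varpi V$. So its image $\overline V$ in $\mathcal B/\varpi\mathcal B$ has dimension $b$ over $\FF$.

Let $g\in V$ with $\overline g\neq0$. Then $\overline g$ vanishes along $A$ to some order $j<b$, and has a leading coefficient $\gamma\in(N_A^*)^{\otimes j}\otimes\FF(A)^s$. We claim that
\begin{equation}\label{const}
\gamma\,\theta_{12}^{\,j}\in\FF .
\end{equation}
It suffices to show that this algebraic function has no pole at any place $v$.

In coordinates at $v$, write the Newton interpolation formula
\[
g=\sum_{l=0}^{b-1}g_lP_l,\qquad P_l=(y-y_1)\cdots(y-y_l).
\]
The $g_l\in\Lambda$ are divided differences of constants at the points $y_i$. We have $\overline g_l=0$ for $l<j$, and $\gamma=\overline g_jy^j$. If $v$ is not over a node, then Lemma \ref{regular} gives $g_l\in R[[x]][1/p]\cap\Lambda=R[[x]]$, and there is no pole.

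At a node we use the notation of \S\ref{node}. The $g_l$ are Laurent series in $\xi$ with coefficients in $R$, convergent on $J$. By Proposition \ref{noexcess} we must show that $\ord\overline g_j\geq j\sigma$. The equation $X(\overline g)=0$ gives $\ord\overline g_j\equiv j\sigma\pmod p$. So if the inequality fails, then $\ord\overline g_j-j\sigma\le-p/\beta$. Consider
\[
\phi(t)=\max_l|g_lx^{-l\sigma}|_t .
\]
Its logarithm is convex in $\log t$. Its limit at $t=1$ is $1$, and this limit is attained by the term $l=j$. Hence its slope is at most $-p/\beta$ on all of $J$. Across the middle third of $J$,
\begin{equation}\label{varies}
\log\phi\ \text{ varies by at least }\ \frac{p}{3\beta\mu}\log\frac1{|p|} .
\end{equation}

We now bound this variation from above. The derivation $\nabla=x\partial_x+F\partial_y$ acts on the polynomials in $y$ modulo $P_b$, with coefficients analytic in $\xi$ on $J$. This module has a horizontal basis, formed by the idempotents of the sheets. As $\nabla$ preserves each ideal $(P_l)$, we have $\nabla P_l=\sum_{i\geq l}G_{il}P_i$. On $\{|x|=t,\ |y|\le t\}$ the operator $\nabla$ has norm at most $1$, and the $P_l/x^l$ are an orthonormal basis of the quotient. Thus $|G_{il}|_t\le t^{l-i}$.

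Choose a constant $\tau$ with $|\tau|=|q|^{1+\sigma}$, and put $Q_l=(x^\sigma/\tau)^lP_l$. In this basis the entries below the diagonal are $G_{il}(\tau/x^\sigma)^{i-l}$, which are bounded by $1$ on $J$. The diagonal entries are $xu_l'/u_l$, where $u_l=Q_l(x,y_{l+1})$. By Proposition \ref{noexcess}, $u_l$ has constant absolute value on $J$. Rescale it to have absolute value $1$, and divide $Q_l$ by it. This changes no norms and makes the matrix strictly triangular.

Lemma \ref{triangular} applies with $\omega=1/(\beta\mu)$. It shows that the norm $\max_l|g_l\tau^lx^{-l\sigma}|_t$ of the horizontal section $g$ is constant on the middle third of $J$. This norm lies between $|p|^{1+\sigma}\phi(t)$ and $\phi(t)$. So $\log\phi$ varies there by at most $(1+\sigma)\log(1/|p|)$. Since $p/\mu\geq c$, this contradicts (\ref{varies}), and (\ref{const}) is proved.

By (\ref{const}), the filtration of $\overline V$ by the order of vanishing along $A$ has quotients of dimension at most one. There are only $b$ possible orders and $\dim\overline V=b$, so all of them occur. In particular some $\overline g$ has order one. In other words, there is an equation $f$ of $A$, on an \'etale neighborhood of its generic point in $\overline S$, with $X(f)\in(f^b)$. Then also $X^p(f)\in(f^b)$. Completing $f$ to a system of coordinates, we see that $f^b$ divides $X\wedge X^p$. \cqd

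\noindent{\it Proof of Theorem \ref{key}}: Every component $A$ of $\overline C$ is invariant, so it lies in $\Delta_p$. By Propositions \ref{heavy} and \ref{divides}, either $\mu_A=O(1)$ or $\mu_AA\le\Delta_p$. Therefore $\deg C=O(\deg\Delta_p)=O(p)$. \cqd

\section{Computing the Invariant Curves}

\begin{theorem}\label{precise}
There is an algorithm which takes as input any foliation on $\PC$ defined over $\overline\Q$ and, when it halts, returns a bound for the degrees of its irreducible invariant curves. It halts unless both of the following conditions hold:
\begin{enumerate}
\item the foliation has no non--integrable singularity;
\item the class $L$ is non--zero, nef, and has no effective multiple.
\end{enumerate}
\end{theorem}

\pf Compute $S$, $L$ and $\mathcal T$. If $L=0$ we are done. Otherwise compute the integer $c$ of Theorem \ref{key}, put $\eta=(12c^2)^{-2}$, and run three searches in parallel:
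\begin{itemize}
\item for an irreducible curve $B$ with $L\cdot B<0$;
\item for an effective multiple of $L$;
\item for a non--integrable singularity together with an $\eta$--certificate.
\end{itemize}
By Propositions \ref{primes} and \ref{mult}, one of them succeeds unless (1) and (2) hold. In the first two cases Proposition \ref{easy} gives the bound.

In the third case we obtain the numbers $T_0$ and $n_1$. A rational first integral would give a holomorphic one at each reduced singularity, so there is none. By \cite{J} there are finitely many invariant curves, and their union $C$ is defined over $\K$. Suppose that
\[
n=\deg C\geq4c\max(c,T_0,n_1).
\]
There is a prime with $n/(4c)\le p\le n/(2c)$ for which $\overline\F$ is not $p$--closed. The multiplicities of $\overline C$ are at most $3\sqrt\eta\,n=n/(4c^2)\le p/c$. Theorem \ref{key} gives $n\le cp\le n/2$, which is absurd. So $4c\max(c,T_0,n_1)$ is a bound. \cqd

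\noindent{\it Proof of Theorem \ref{main}}: Theorem \ref{precise} gives a bound $n$ for the degrees in $\PC$. As there is no rational first integral, the extactic curve $\mathcal E_n$ is not identically zero, and it is divisible by the equation of every irreducible invariant curve of degree at most $n$, see \cite[Theorem 2]{P1}. It remains to factor $\mathcal E_n$ and to test each factor. \cqd

For quadratic vector fields we get a result on limit cycles with no hypothesis on the singularities.

\begin{corollary}
There is an algorithm which finds all the algebraic limit cycles of any real quadratic vector field with algebraic coefficients.
\end{corollary}

\pf We recall some classical facts. A singular point inside a periodic orbit has no real eigenvalue. Otherwise, in suitable affine coordinates centered at it, $\dot y$ would be a constant multiple of $x^2$ on the line $y=0$, and the orbit could not cross this line in both directions. So, by the index formula, a periodic orbit surrounds exactly one singular point, which is a non--degenerate focus or center. By the analyticity of the return maps, the orbit is a limit cycle exactly when this point is a focus. The two cases are distinguished by the trace and the first three Lyapunov constants \cite{Ba}.

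If there is no focus, there is no limit cycle. A focus is a non--integrable singularity, so otherwise Theorem \ref{main} lists all the invariant algebraic curves. By real quantifier elimination we then find their ovals which contain no singular point and surround a focus. \cqd

\section{Final Remarks}

We have not settled the problem for the foliations satisfying both conditions of Theorem \ref{precise}. The non--integrable singularity serves only to supply primes for which $\overline\F$ is not $p$--closed. The conjecture of Ekedahl, Shepherd--Barron and Taylor predicts infinitely many such primes for every foliation without rational first integral; it is open even on surfaces, see \cite{Liu}. An effective form of it, giving such a prime between $T$ and a computable multiple of $T$ for all large $T$, would remove the hypothesis from the degree bound in Theorem \ref{main}.

Our bound depends on the arithmetic of the coefficients and on the outcome of a search, and we make no claim about its size. It would be interesting to know whether, for foliations with a non--integrable singularity, there is a bound depending only on the degree and on the local types of the singularities.

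\begin{thebibliography}{99}

\bibitem{Ba} N. N. Bautin, {\it On the number of limit cycles which appear with the variation of coefficients from an equilibrium position of focus or center type}, Amer. Math. Soc. Transl. 100 (1954).

\bibitem{Be} V. G. Berkovich, {\it \'Etale cohomology for non--Archimedean analytic spaces}, Publ. Math. IHES 78 (1993).

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem{Br} M. Brunella, {\it Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{CC} A. Campillo and M. Carnicer, {\it Proximity inequalities and bounds for the degree of invariant curves by foliations of $\PC$}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{Ca} M. Carnicer, {\it The Poincar\'e problem in the nondicritical case}, Ann. of Math. 140 (1994).

\bibitem{CL} D. Cerveau and A. Lins Neto, {\it Holomorphic foliations in $\mathbb{CP}(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier 41 (1991).

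\bibitem{CGG} J. Chavarriga, H. Giacomini and M. Grau, {\it Necessary conditions for the existence of invariant algebraic curves for planar polynomial systems}, Bull. Sci. Math. 129 (2005).

\bibitem{Ch} G. Ch\`eze, {\it Computation of Darboux polynomials and rational first integrals with bounded degree in polynomial time}, J. Complexity 27 (2011).

\bibitem{ChL} C. Christopher and J. Llibre, {\it A family of quadratic polynomial differential systems with invariant algebraic curves of arbitrarily high degree without rational first integrals}, Proc. Amer. Math. Soc. 130 (2002).

\bibitem{CLP} G. Cousin, A. Lins Neto and J. V. Pereira, {\it Toward effective Liouvillian integration}, arXiv:1604.05276.

\bibitem{DFMM} L. G. S. Duarte, I. M. Fagundes, S. Martins and L. A. C. P. da Mota, {\it Prescribing the cofactor: computing Darboux polynomials of planar polynomial vector fields from local data at the singularities}, arXiv:2612.09890.

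\bibitem{DR} B. Dwork and P. Robba, {\it Effective $p$--adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem{GM} C. Galindo and F. Monserrat, {\it The Poincar\'e problem, algebraic integrability and dicritical divisors}, arXiv:1110.2973.

\bibitem{GeM} Y. Genzmer and R. Mol, {\it The Poincar\'e problem in the dicritical case}, arXiv:1608.07217.

\bibitem{SGA} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{J} J.-P. Jouanolou, {\it \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, {\it Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977.

\bibitem{Liu} Y. Liu, {\it Holonomy and integrability of $p$--closed foliations}, arXiv:2608.26813.

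\bibitem{Ma} D. W. Masser, {\it Linear relations on algebraic groups}, in New advances in transcendence theory, Cambridge Univ. Press, 1988.

\bibitem{MM} J.-F. Mattei and R. Moussu, {\it Holonomie et int\'egrales premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem{McQ} M. McQuillan, {\it Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008).

\bibitem{Me} W. Mendson, {\it Foliations on smooth algebraic surfaces over positive characteristic}, arXiv:2206.07076.

\bibitem{MO} J. Moulin Ollagnier, {\it About a conjecture on quadratic vector fields}, J. Pure Appl. Algebra 165 (2001).

\bibitem{P1} J. V. Pereira, {\it Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier 51 (2001).

\bibitem{P2} J. V. Pereira, {\it Invariant hypersurfaces for positive characteristic vector fields}, J. Pure Appl. Algebra 171 (2002).

\bibitem{P3} J. V. Pereira, {\it On the Poincar\'e problem for foliations of general type}, Math. Ann. 323 (2002).

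\bibitem{PS} M. J. Prelle and M. F. Singer, {\it Elementary first integrals of differential equations}, Trans. Amer. Math. Soc. 279 (1983).

\bibitem{Ri} R. H. Risch, {\it The solution of the problem of integration in finite terms}, Bull. Amer. Math. Soc. 76 (1970).

\bibitem{Wa} S. Walcher, {\it On the Poincar\'e problem}, J. Differential Equations 166 (2000).

\end{thebibliography}

\end{document}
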